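\documentclass[a4paper,12pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,mathtools,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[left=2cm,right=2cm,bottom=3cm,top=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\RedeclareSectionCommand[afterskip=-1em]{subsubsection}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
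\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}
\newenvironment{bfproof}[1][\proofname]
{\begin{proof}[\normalfont\bfseries #1]}{\end{proof}}

\title{A M\"obius-Invariant Parametric Willmore Flow\\
and the Energy Threshold $12\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a gradient flow of the Willmore energy for conformally
parametrized closed surfaces in $S^3$ that commutes with M\"obius
transformations. It deforms every immersed sphere of energy at most
$12\pi$ to a round sphere, and every surface of energy at most $8\pi$,
whatever its genus, to a Willmore surface. Up to $12\pi$, convergence
can fail only through degeneration of the conformal class. It follows
that the immersed spheres of energy at most $12\pi$ deformation retract
onto the round ones. This is false for every larger bound, so the
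constant $12\pi$ is optimal for any flow.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

We show that the parametric Willmore flow, once it is made invariant
under the M\"obius group, converges under a bound on the energy alone.
The bound is $8\pi$ in every genus, and $12\pi$ for spheres.

\subsubsection*{Willmore Surfaces.}
Let $\Sigma$ be a closed, connected, oriented surface and let
$\Phi:\Sigma\to S^3\subset\R^4$ be a smooth immersion. Denote by $g$
the induced metric, by $N$ the unit normal, by $A$ the second
fundamental form, by $A^\circ$ its tracefree part and by
$H=\frac12\tr_gA$ the mean curvature. The \emph{Willmore energy}
\begin{equation}\label{eq:W}
\W(\Phi)=\int_\Sigma(1+H^2)\,d\sigma_g
=\frac12\int_\Sigma|A^\circ|_g^2\,d\sigma_g+2\pi\chi(\Sigma)
\end{equation}
is invariant under M\"obius transformations, and equals
$\int H^2d\sigma$ for any compact stereographic image in $\R^3$. Its
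$L^2$-gradient is
\[
\delta\W=wN,\qquad w=\Delta_gH+|A^\circ|_g^2H,
\]
and $\Phi$ is a \emph{Willmore immersion} if $w=0$. The least value of
$\W$ is $4\pi$, attained by round spheres. By the inequality of
\textsc{Li} and \textsc{Yau} \cite{LY}, a point of multiplicity $m$
forces $\W\geq4\pi m$.

\subsubsection*{Willmore Flows.}
One hopes to use a gradient flow of $\W$ to produce Willmore surfaces
and to understand the topology of spaces of immersions. The
\emph{classical} flow $\partial_t\Phi=-\delta\W$ in $\R^3$ was first
analysed by \textsc{Simonett} \cite{Sim} and by \textsc{Kuwert} and
\textsc{Sch\"atzle} \cite{KS1,KS2}. The main convergence result for it
is the following.

\begin{theorem*}[\cite{KS3}]
The classical flow of an immersed sphere with $\W\leq8\pi$ exists for
all times and converges to a round sphere.
\end{theorem*}

\textsc{Blatt} \cite{Bla} showed that $8\pi$ cannot be raised, even for
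spheres of revolution. In positive genus, convergence is known near a
local minimizer, by \textsc{Chill}, \textsc{Fa\v{s}angov\'a} and
\textsc{Sch\"atzle} \cite{CFS} (see also \cite{MoN}), and under
symmetry assumptions. In particular \textsc{Dall'Acqua},
\textsc{M\"uller}, \textsc{Sch\"atzle} and \textsc{Spener} \cite{DMSS}
proved it for tori of revolution below $8\pi$. We know of no
convergence theorem in positive genus whose only hypothesis is an
energy bound.

One difficulty is that the classical flow does not share the M\"obius
invariance of the energy. \textsc{Jakob} \cite{Jak1,Jak2} restores the
invariance by multiplying the velocity by $|A^\circ|^{-4}$. This
requires that there be no umbilic point, so it applies to tori only.

\textsc{Palmurella} and \textsc{Rivi\`ere} \cite{PR1,PR2} introduced a
parametric approach. They add a tangential velocity that keeps $\Phi$
conformal for a metric $h$ of constant curvature, $g=\e^{2\lambda}h$.
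The leading term of the classical flow then becomes
$\frac12\e^{-4\lambda}\Delta_h^2\Phi$, and control of the conformal
factor is a central issue. We remove the coefficient $\e^{-4\lambda}$
from the equation. This single change makes the flow M\"obius invariant.

\subsubsection*{Invariant Willmore Flows.}
Let $\mathscr M$ be the set of smooth metrics on $\Sigma$ with constant
curvature and area $4\pi$. A \emph{conformal pair} $(\Phi,h)$ consists
of a smooth immersion $\Phi:\Sigma\to S^3$ and a metric
$h\in\mathscr M$ with $g=\e^{2\lambda}h$. In positive genus $h$ is
determined by $\Phi$. On the sphere there is a three-parameter family of
choices, and any of them will do.

\begin{definition}\label{def:flow}
An \emph{invariant Willmore flow} is a smooth curve of conformal pairs
with
\begin{equation}\label{eq:flow}
\partial_t\Phi=-\e^{4\lambda}\,\delta\W+d\Phi(U),
\end{equation}
where $\partial_th$ is tracefree and divergence-free, and the vector
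field $U$ is $L^2(h)$-orthogonal to the conformal Killing fields of $h$.
\end{definition}

These conditions determine $U$ and $\partial_th$; on the sphere $h$ does
not move. Every conformal pair is the initial datum of a unique maximal
flow (Appendix \ref{app}), and
\begin{equation}\label{eq:energy}
\frac{d}{dt}\W(\Phi)=-D^2,\qquad
D:=\|\e^{3\lambda}w\|_{L^2(\Sigma,h)}.
\end{equation}
We call a conformal pair on $S^2$ a \emph{sphere of revolution} if $\Phi$
intertwines a nontrivial one-parameter group of isometries of $h$ with
a group of rotations of $S^3$. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $(\Phi(t),h(t))$, $t\in[0,T)$, be a maximal invariant Willmore flow
with $\W(\Phi(0))\leq12\pi$. Then either the injectivity radius of
$h(t)$ tends to zero as $t\to T$, or $T=\infty$ and $(\Phi(t),h(t))$
converges in $C^\infty$ to a conformal pair whose immersion is Willmore.
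Moreover:
\begin{enumerate}[label=(\roman*)]
\item If $\Sigma=S^2$, the flow converges to a round sphere, and
$\W-4\pi$ decays exponentially. For spheres of revolution this holds
with no restriction on the energy.
\item If $\Sigma$ is a torus, then $T=\infty$.
\item If $\W(\Phi(0))\leq8\pi$, the flow exists for all times and
converges, whatever the genus.
\end{enumerate}
\end{theorem}

No reparametrization or M\"obius renormalization is needed for the
convergence. The constant $8\pi$ in (iii) is optimal for tori
(Remark \ref{rmk:tori}).

\subsubsection*{The Space of Immersed Spheres.}
For $c\geq4\pi$ let $\mathscr I_c$ be the space of immersions
$S^2\to S^3$ with $\W\leq c$, in the $C^\infty$ topology. Then
$\mathscr I_{4\pi}$ consists of the parametrized round spheres. By
\textsc{Smale}'s theorem \cite{Sma} it is homotopy equivalent to $SO(4)$.

\begin{theorem}\label{thm:top}
\begin{enumerate}[label=(\roman*)]
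\item If $c\leq12\pi$, then $\mathscr I_{4\pi}$ is a strong deformation
retract of $\mathscr I_c$.
\item If $c>12\pi$, then $\mathscr I_c$ contains a loop that is not
homotopic to a loop in $\mathscr I_{4\pi}$, even through immersions of
arbitrary energy. In particular $12\pi$ is optimal in
Theorem \ref{thm:main}(i).
\end{enumerate}
\end{theorem}

So $12\pi$ is exactly the level at which the topology of the space of
spheres first changes, although by \textsc{Bryant} \cite{Bry} there is no
Willmore sphere with energy strictly between $4\pi$ and $16\pi$.

The closest earlier result is due to \textsc{M\"ader-Baumdicker} and
\textsc{Seidel} \cite{MBS}. By gluing classical flows, they show that
the spheres in $\R^3$ with energy at most $12\pi$ form four regular
homotopy classes. Two of these contain no round sphere, and there the
classical flow cannot avoid singularities. Theorem \ref{thm:top} shows
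that this obstruction disappears when surfaces may cross the point at
infinity, and it determines the whole homotopy type.

In positive genus we obtain a min-max principle with smooth embedded
solutions; compare the viscosity method of \textsc{Rivi\`ere}
\cite{Riv4}, which produces branched spheres.

\begin{corollary}\label{cor:minmax}
Let $\Sigma$ have positive genus, let $X$ be a compact space, and let
$\mathcal F$ be a homotopy class of maps from $X$ to the space of
immersions $\Sigma\to S^3$. If
$\beta=\inf_{f\in\mathcal F}\max_X\W\circ f$ is less than $8\pi$, there
is a Willmore embedding of $\Sigma$ with energy $\beta$.
\end{corollary}

We take from \cite{PR1} the strategy of proving an elliptic estimate on
each time slice and integrating it in time. Here the estimate is
\begin{equation}\label{eq:core}
\|\e^{-\lambda}A^\circ\|_{W^{2,2}(\Sigma,h)}\leq C(1+D).
\end{equation}
It is M\"obius invariant, and it needs neither small energy nor a bound
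on $\lambda$. We prove it by blowing up in the domain. The limit is then
a Willmore immersion of the whole plane, so the catenoid, which is
responsible for the threshold $8\pi$, cannot appear. The end of an
immersed plane has odd multiplicity, as follows from the work of
\textsc{White} \cite{Whi} and of \textsc{M\"uller} and
\textsc{\v{S}ver\'ak} \cite{MSv}. Multiplicity one is a removable
singularity, and multiplicity three costs $12\pi$. For sequences of
exact Willmore tori with bounded conformal class, compactness up to this
level was proved by \textsc{Marque} \cite{Mar}.

\subsubsection*{Final Comments.}
Theorem \ref{thm:main} concerns the flow \eqref{eq:flow} with smooth
data; it makes no claim about the classical flow. Theorem \ref{thm:top}
and Corollary \ref{cor:minmax} are statements about the energy itself.

It is asked in \cite{PR1} whether the conformal class can degenerate in
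finite time along a conformal Willmore flow. For invariant flows of tori
the answer is no, at any energy: see \eqref{eq:torus}. In genus at least
two and above $8\pi$ we leave the question open.

\section{Preliminaries}

The following results from the literature will be used.

\begin{theorem}[\cite{Bry}]\label{thm:Bryant}
A Willmore immersion $S^2\to S^3$ with $\W<16\pi$ is a round sphere.
\end{theorem}

\begin{theorem}[{\cite[Section 3]{KL}, \cite{MSv}}]\label{thm:branch}
Let $f:\CC\to\R^n$ be a smooth conformal immersion with finite area and
square integrable second fundamental form. Then $f$ extends to a
$W^{2,2}$ map on $S^2=\CC\cup\{\infty\}$. In the coordinate $\zeta=1/z$
its conformal factor is $|\zeta|^{m-1}\e^{\omega}$, with $\omega$
continuous and $m\geq1$ an integer. Its Gauss curvature and mean
curvature vector satisfy
\[
\int K_g\,d\sigma_g=2\pi(m+1),\qquad
\int|\vec H|^2d\sigma_g\geq4\pi m.
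\]
\end{theorem}

\begin{theorem}[\cite{Riv1,Riv2}, see also \cite{PR1}]\label{thm:reg}
Let $f\in W^{2,2}(S^2,\R^3)$ be conformal, with conformal factor bounded
above and away from zero. Its Willmore operator is defined as a
distribution, and
\begin{equation}\label{eq:weak}
|(\delta\W,\varphi)|\leq
C\int_{S^2}\big(|A||\nabla^2\varphi|+|A|^2|\nabla\varphi|\big)
\qquad\text{for }\varphi\in C^\infty(S^2,\R^3).
\end{equation}
If this distribution vanishes, $f$ is a smooth Willmore immersion.
\end{theorem}

\begin{theorem}[\cite{KS4,KL,Riv3}, \cite{MN}]\label{thm:moduli}
For every $\delta>0$, the injectivity radius $\inj h$ has a positive
lower bound on the set of conformal pairs on $\Sigma$ with
$\W\leq8\pi-\delta$.
\end{theorem}

\begin{remark}
In genus $p\geq2$, the references \cite{KS4,KL,Riv3} also require $\W$ to
stay below the numbers $4\pi+\sum_i(\beta_{p_i}-4\pi)$. Here
$p=\sum_ip_i$ with $1\leq p_i<p$, and $\beta_q$ is the infimum of $\W$ in
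genus $q$. By \textsc{Marques} and \textsc{Neves} \cite{MN}, these
numbers are at least $4\pi^2-4\pi>8\pi$.
\end{remark}

\begin{theorem}[\cite{CFS}]\label{thm:LS}
Let $f_*:\Sigma\to\R^3$ be a Willmore immersion. There are
$\theta\in(0,\frac12]$ and $C>0$ such that
$|\W(f)-\W(f_*)|^{1-\theta}\leq C\|\delta\W(f)\|_{L^2}$ for all $f$ in a
$C^\infty$ neighbourhood of $f_*$.
\end{theorem}

By Mumford's compactness theorem, the metrics in $\mathscr M$ with
$\inj h\geq\delta$ form a compact set modulo diffeomorphisms. The
constants in Sobolev, interpolation and elliptic estimates are uniform
on this set. We write $*$ for linear combinations of contractions formed
with the metric and the area form. We shall often use the
Gagliardo--Nirenberg--Moser inequality
\begin{equation}\label{eq:Moser}
\|\nabla^{i_1}f_1*\dots*\nabla^{i_m}f_m\|_{L^2}
\leq C\sum_l\|f_l\|_{W^{i,2}}\prod_{l'\neq l}\|f_{l'}\|_{L^\infty},
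\qquad i=i_1+\dots+i_m.
\end{equation}

\section{Consequences of M\"obius Invariance}

We use the light cone formalism of \textsc{Bryant} \cite{Bry} and of
\textsc{Burstall}, \textsc{Pedit} and \textsc{Pinkall} \cite{BPP}. The
tensors $a$ and $s$ below are real forms of the Hopf differential and
the Schwarzian derivative of \cite{BPP}. For completeness we derive the
identities that we need.

M\"obius transformations of $S^3$ are the elements of $O^+(4,1)$, acting
on the null rays through the points $(x,1)\in\R^{4,1}$, $x\in S^3$. Let
$\Phi$ be an immersion and let $h=\e^{-2\lambda}g$ be any conformal
metric, with Gauss curvature $K$. From now on derivatives, traces and
norms refer to $h$. Set
\[
\psi=\e^{-\lambda}(\Phi,1),\qquad Y=(N,0)+H(\Phi,1),\qquad
v=-\e^{3\lambda}w .
\]
Then $\psi$ is the unique lift of $\Phi$ to the future light cone with
$\langle d\psi,d\psi\rangle=h$. The unit vector $Y$ is orthogonal to
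$\psi$ and $d\psi$, and
\[
a:=\langle\nabla^2\psi,Y\rangle=\e^{-\lambda}A^\circ
\]
is tracefree; these properties determine $Y$ up to sign. Let $\hat\psi$
be the null vector orthogonal to $d\psi$ and $Y$ with
$\langle\psi,\hat\psi\rangle=-1$. Differentiating the scalar products
between these vectors gives
\begin{equation}\label{eq:frame}
\begin{aligned}
\nabla_i\nabla_j\psi&=a_{ij}Y+h_{ij}\hat\psi-S_{ij}\psi,\\
\nabla_iY&=-a_{ij}\nabla^j\psi+b_i\psi,\\
\nabla_i\hat\psi&=-S_{ij}\nabla^j\psi+b_iY,
\end{aligned}
\end{equation}
for a symmetric tensor $S$ and a one-form $b$. Let $s=S^\circ$ be the
tracefree part of $S$.

\begin{lemma}\label{lem:structure}
We have $b=\dv a$, $\tr S=K+\frac12|a|^2$, and
\begin{equation}\label{eq:a}
\dv\dv a=-v-\langle a,s\rangle,\qquad\curl\dv a=a*s.
\end{equation}
If $K$ is constant, then also
\begin{equation}\label{eq:s}
\dv s=a*\nabla a.
\end{equation}
\end{lemma}

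\begin{bfproof}
Since $a_{ij}a^j_l=\frac12|a|^2h_{il}$, equations \eqref{eq:frame} give
\begin{align*}
\Delta\nabla_i\psi&=\big((\dv a)_i+b_i\big)Y
+\big(a_{ij}b^j-(\dv S)_i\big)\psi
-\big(\tfrac12|a|^2h_{il}+2S_{il}\big)\nabla^l\psi,\\
\nabla_i\Delta\psi&=2b_iY-(\nabla_i\tr S)\psi
-\big((\tr S)h_{il}+2S_{il}\big)\nabla^l\psi .
\end{align*}
The difference is $K\nabla_i\psi$. This yields the formulas for $b$ and
$\tr S$, as well as $(\dv S)_i=a_{ij}b^j+\nabla_i\tr S$, which implies
\eqref{eq:s}.

The coefficient of $\psi$ in $\nabla_k\nabla_iY$ is
$\nabla_kb_i+a_{ij}S^j_k$. Its symmetry in $k,i$ is the second equation
of \eqref{eq:a}. Taking the trace of $\nabla^2Y$, we get
\[
\Delta Y+\langle\nabla_iY,\nabla^iY\rangle Y
=\big(\dv b+\langle a,s\rangle\big)\psi .
\]
The left-hand side, multiplied by $d\sigma_h$, does not depend on the
choice of $h$ in the conformal class. For $h=g$ we have $b=dH$ and
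$s=HA^\circ$, so it equals $w\,(\Phi,1)\,d\sigma_g$. Hence
$\dv b+\langle a,s\rangle=\e^{3\lambda}w$.
\end{bfproof}

For fixed $h$, a M\"obius transformation $M$ replaces
$\psi,Y,\hat\psi$ by $M\psi,MY,M\hat\psi$, the normal being carried
along. Therefore $a$, $s$, $v$ and $D=\|v\|_{L^2}$ are M\"obius
invariant. By \eqref{eq:W}, on a closed surface
\begin{equation}\label{eq:L2}
\|a\|_{L^2}^2=2\W(\Phi)-4\pi\chi(\Sigma).
\end{equation}
In a complex coordinate, the principal parts of \eqref{eq:a} and
\eqref{eq:s} are multiples of $\partial_{\bar z}^2a_{zz}$ and
$\partial_{\bar z}s_{zz}$. Both systems are thus elliptic.

\begin{lemma}\label{lem:limit}
Let $\Phi_k:\Sigma\to S^3$ be immersions, conformal for metrics $h_k$ of
constant curvature. Suppose that open subsets of $\Sigma$ are identified
with an exhaustion of a connected surface $\Omega$, in such a way that
$h_k\to h$ smoothly on compact sets, $a_k$ is bounded in
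$W^{2,2}_\loc$, and $s_k$ is bounded in $L^\infty_\loc$. Then along a
subsequence $a_k\to a$ in $W^{1,4}_\loc$ and $s_k\to s$ locally
uniformly.

If $\dv\dv a+\langle a,s\rangle=0$, then $a$ and $s$ are the invariants
of a smooth conformal Willmore immersion $\Phi:(\Omega,h)\to S^3$ with
\[
\W(\Phi):=\int_\Omega(1+H^2)\,d\sigma_g\leq\liminf_k\W(\Phi_k).
\]
\end{lemma}

\begin{bfproof}
By \eqref{eq:s}, $s_k$ is bounded in $W^{1,4}_\loc$, so the first claim
follows from compact embeddings. Under the additional assumption the
limit solves \eqref{eq:a} and \eqref{eq:s} with $v=0$. It is smooth by
elliptic bootstrapping.

Given a local orthonormal frame $e_1,e_2$, the matrix
$F=(\psi,d\psi(e_1),d\psi(e_2),Y,\hat\psi)$ has a fixed Gram matrix.
After M\"obius transformations, which do not change $\W(\Phi_k)$, we may
assume that all $F_k$ agree at one point. Equations \eqref{eq:frame}
read $dF_k=F_k\,\omega_k$, where $\omega_k$ converges in $L^4_\loc$ to a
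smooth form. On a disc $B$ of radius $r$, Morrey's inequality gives
\[
\operatorname{osc}_BF_k\leq Cr^{1/2}\|\omega_k\|_{L^4(B)}\sup_B|F_k|.
\]
Using chains of small discs, we see that $F_k$ is bounded in
$L^\infty_\loc$, hence in $W^{1,4}_\loc$. A subsequence converges
locally uniformly to a solution $F$ of the limit equations
\eqref{eq:frame}, with the same Gram matrix. Then $F$ is smooth, and its
first column is the lift of a conformal immersion with invariants $a,s$
and with $v=0$. Finally, the nonnegative densities
$(1+H^2)\,d\sigma_g=(1+Y_5^2)\,\psi_5^{-2}d\sigma_h$ converge locally
uniformly, which gives the energy bound.
\end{bfproof}

\begin{lemma}\label{lem:evolution}
Along an invariant Willmore flow,
\begin{equation}\label{eq:psi}
\partial_t\psi=vY-\tfrac12(\dv U)\psi+d\psi(U),\qquad
(\Lie_Uh)^\circ-\partial_th=2va,
\end{equation}
and
\begin{equation}\label{eq:parabolic}
\partial_ta+\tfrac12\Delta^2a=\mathcal R,
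\end{equation}
where $\mathcal R$ is a linear combination of contractions of the
following tensors, with coefficients depending only on $\Sigma$:
\[
\nabla^2(s*a),\quad vs,\quad U*\nabla a,\quad\nabla U*a,\quad
\partial_th*a,\quad\nabla^2a,\quad a .
\]
\end{lemma}

\begin{bfproof}
The normal speed in \eqref{eq:flow} is $\e^\lambda v$. So
$\partial_t\psi=vY+\rho\psi+d\psi(U)$ for some function $\rho$. By
\eqref{eq:frame},
\[
\partial_th=-2va+2\rho h+\Lie_Uh .
\]
As $\partial_th$ is tracefree, \eqref{eq:psi} follows.

The term $d\psi(U)$ contributes $\Lie_Ua$ to $\partial_ta$. Consider the
remaining variation $\dot\psi=vY+\rho\psi$. The orthogonality relations
give $\dot Y=v\hat\psi-d\psi(\nabla v)$ modulo $\psi$. Differentiating
$a_{ij}=-\langle\nabla_iY,\nabla_j\psi\rangle$, we find
$\dot a=\nabla^2v+vs+\rho a$ modulo multiples of $h$. Hence
\[
(\partial_ta)^\circ=(\nabla^2v)^\circ+vs+\rho a+(\Lie_Ua)^\circ,
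\qquad\tr\partial_ta=\langle\partial_th,a\rangle .
\]
Now insert $v=-\dv b-\langle a,s\rangle$. The form $\nabla\dv b$ differs
from $\Delta b-Kb$ by the rotated gradient of $\curl b=a*s$. The
symmetric tracefree part of $\nabla b$ is $\frac12\Delta a$ plus a
constant multiple of $Ka$. Commuting derivatives gives
\eqref{eq:parabolic}.
\end{bfproof}

The second equation in \eqref{eq:psi} is the $L^2$-orthogonal
decomposition of $2va$ into an element of the range of the elliptic
operator $U\mapsto(\Lie_Uh)^\circ$ and an element of its
finite-dimensional cokernel. It determines $U$ and $\partial_th$ from
$va$ and $h$. So \eqref{eq:psi} shows that the flow commutes with
M\"obius transformations. Moreover, if $\inj h\geq\delta$ and
$1<p<\infty$,
\begin{equation}\label{eq:U}
\|\partial_th\|_{C^j}\leq C\|va\|_{L^1}\leq C\|a\|_{L^2}D,\qquad
\|U\|_{W^{j+1,p}}\leq C\|va\|_{W^{j,p}},
\end{equation}
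with $C=C(\Sigma,\delta,j,p)$.

\section{Estimates of Elliptic Type}

We call a conformal pair \emph{$\delta$-admissible} if
$\inj h\geq\delta$ and either $\W\leq12\pi-\delta$, or the pair is a
sphere of revolution with $\W\leq1/\delta$. The goal of this section is
a strengthened form of \eqref{eq:core}.

\begin{theorem}\label{thm:elliptic}
There is $C=C(\Sigma,\delta)$ such that every $\delta$-admissible pair
satisfies
\begin{gather}
\|a\|_{L^\infty}^2+\|s\|_{L^\infty}
\leq C\big(1+\min\{D,\|a\|_{W^{2,2}}\}\big),\label{eq:sup}\\
C^{-1}(1+D)\leq1+\|a\|_{W^{2,2}}\leq C(1+D).\label{eq:equiv}
\end{gather}
If $\Sigma=S^2$, then in addition
\begin{equation}\label{eq:gap}
\W(\Phi)-4\pi\leq CD^2.
\end{equation}
\end{theorem}

\subsection{Entire Willmore Immersions}

\begin{proposition}\label{prop:Liouville}
Let $\Phi:\CC\to S^3$ be a smooth conformal Willmore immersion, with
invariants $a,s$ relative to the Euclidean metric. Assume that
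$\W(\Phi)<\infty$ and $a\in L^2$. If $\W(\Phi)<12\pi$, or if $a$ is
invariant under a nontrivial one-parameter group of motions of $\CC$,
then $a=0$ and $s=0$.
\end{proposition}

\begin{bfproof}
\textit{Step 1: $a=0$ if $\W(\Phi)<12\pi$.}
As a map into $\R^4$, $\Phi$ has finite area. Its second fundamental
form has squared norm $|A^\circ|_g^2+2(1+H^2)$, and
$|\vec H|^2=1+H^2$. So Theorem \ref{thm:branch} applies, and the
multiplicity at infinity satisfies $m\leq2$.

The image of the extended map is compact and has measure zero. Project
stereographically from a point outside it. We obtain $f:S^2\to\R^3$, to
which Theorem \ref{thm:branch} applies with the same $m$. The Gauss map
$N_f$ belongs to $W^{1,2}(S^2,S^2)$, so it has an integer degree, and
\[
2\pi(m+1)=\int K_g\,d\sigma_g=4\pi\deg N_f .
\]
Thus $m$ is odd, and $m=1$. The conformal factor of $f$ is therefore
bounded above and away from zero on $S^2$.

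By \eqref{eq:weak}, the distribution $\delta\W(f)$ annihilates
constants. It is also supported at $\infty$. Let $\varphi$ be a test
function and let $\chi_r$ be a standard cut-off function at scale $r$
around $\infty$. Then
\[
(\delta\W,\varphi)=(\delta\W,\varphi_r),\qquad
\varphi_r=\chi_r\,(\varphi-\varphi(\infty)).
\]
The norms $\|\nabla\varphi_r\|_{L^\infty}$ and
$\|\nabla^2\varphi_r\|_{L^2}$ stay bounded as $r\to0$, while the support
of $\varphi_r$ shrinks to a point. So $(\delta\W,\varphi)=0$ by
\eqref{eq:weak}. Theorem \ref{thm:reg} shows that $f$ is a smooth
Willmore sphere. It is round by Theorem \ref{thm:Bryant}, so $a=0$.

\smallskip
\textit{Step 2: $a=0$ in the symmetric case.}
If the group consists of translations, this follows from $a\in L^2$.
Otherwise we may assume that it consists of the rotations about $0$.
The Taylor series of $\kappa=a_{zz}$ at $0$ then contains only the
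monomials $z^j\bar z^{j+2}$. By \eqref{eq:a},
$|\partial_{\bar z}^2\kappa|\leq C|\kappa|$ near $0$. A lowest nonzero
term in the series would violate this inequality, so the series
vanishes. Solutions of the analytic elliptic system \eqref{eq:a},
\eqref{eq:s} with $v=0$ are real analytic. Hence $a=0$.

\smallskip
\textit{Step 3: $s=0$.}
Since $a=0$, the vector $Y$ is constant, and $\Phi$ is a conformal local
diffeomorphism into a round sphere. It has finite area, so it is a
rational map of some degree $d$. Its only possible critical point is
$\infty$. The Riemann--Hurwitz formula gives $2d-2\leq d-1$, so $d=1$.
After a M\"obius transformation,
\[
\psi=\big(z,\tfrac12(|z|^2-1),0,\tfrac12(|z|^2+1)\big)
\in\CC\times\R^3 .
\]
Thus $-s\psi=(\nabla^2\psi)^\circ=0$.
\end{bfproof}

\subsection{Blow-Up in the Domain}

\begin{bfproof}[Proof of Theorem \ref{thm:elliptic}]
By \eqref{eq:L2}, $\|a\|_{L^2}\leq C$. Suppose that \eqref{eq:sup}
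fails. Then there are $\delta$-admissible pairs and points $x_k$ with
\[
\Lambda_k:=\max_\Sigma\big(|a_k|+|s_k|^{1/2}\big)
=\big(|a_k|+|s_k|^{1/2}\big)(x_k),\qquad
\frac{1+\min\{D_k,\|a_k\|_{W^{2,2}}\}}{\Lambda_k^2}\to0 .
\]
Replace $h_k$ by $\Lambda_k^2h_k$. This divides $|a_k|$ by $\Lambda_k$,
divides $|s_k|$, $D_k$ and $\|\nabla^2a_k\|_{L^2}$ by $\Lambda_k^2$, and
leaves $\|a_k\|_{L^2}$ unchanged. In normal coordinates at $x_k$, the new
metrics converge to the Euclidean metric of $\CC$. We now have
$|a_k|+|s_k|^{1/2}\leq1$, with equality at $0$. Along a subsequence,
either $\|v_k\|_{L^2}\to0$ or $\|\nabla^2a_k\|_{L^2}\to0$.

In both cases $a_k$ is bounded in $W^{2,2}_\loc$; in the first case this
follows from \eqref{eq:a}. Lemma \ref{lem:limit} gives limits
$a\in L^2(\CC)$ and $s$ with
\begin{equation}\label{eq:nontrivial}
|a(0)|+|s(0)|^{1/2}=1 .
\end{equation}
They satisfy $\dv\dv a+\langle a,s\rangle=0$. This is clear in the first
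case. In the second case $a$ is affine and square integrable, hence
zero. So $a,s$ are the invariants of a Willmore immersion of $\CC$ with
finite energy.

If $\W(\Phi_k)\leq12\pi-\delta$ for infinitely many $k$, this energy is
less than $12\pi$. Otherwise the pairs are spheres of revolution.
Normalize their Killing fields by $|Z_k(0)|+|\nabla Z_k(0)|=1$. A
subsequence converges to a nonzero Killing field of $\CC$ that preserves
$a$. Either way, Proposition \ref{prop:Liouville} contradicts
\eqref{eq:nontrivial}. This proves \eqref{eq:sup}.

By \eqref{eq:a} and the bound on $\|a\|_{L^2}$,
\[
\|a\|_{W^{2,2}}\leq C\big(1+D+\|s\|_{L^\infty}\big),\qquad
D\leq C\big(\|a\|_{W^{2,2}}+\|s\|_{L^\infty}\big).
\]
So \eqref{eq:equiv} follows from \eqref{eq:sup}.

Finally let $\Sigma=S^2$, where we may take $h$ to be the standard
metric. If \eqref{eq:gap} fails, there are $\delta$-admissible pairs with
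$a_k\neq0$ and $D_k=o(\|a_k\|_{L^2})$. By \eqref{eq:sup},
\eqref{eq:equiv} and Lemma \ref{lem:limit}, a subsequence of $(a_k,s_k)$
converges uniformly to the invariants $(a,s)$ of a Willmore sphere. This
sphere has energy less than $12\pi$, or else $a$ is invariant under a
group of rotations. Proposition \ref{prop:Liouville}, applied in a
stereographic coordinate, gives $a=0$.

On $S^2$ there are no nonzero divergence-free tracefree symmetric
tensors, and no nonzero harmonic one-forms. The first fact and
\eqref{eq:s} give $s=0$. The two facts together show that the elliptic
operator in \eqref{eq:a} is injective. Hence
\[
\|a_k\|_{L^2}\leq C\big(D_k+\|s_k\|_{L^\infty}\|a_k\|_{L^2}\big)
=o(\|a_k\|_{L^2}),
\]
which is absurd.
\end{bfproof}

\section{Invariant Willmore Flows}

We first turn Theorem \ref{thm:elliptic} into a smoothing estimate. Its
constants do not depend on the regularity of the initial datum.

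\begin{proposition}\label{prop:smoothing}
Let an invariant Willmore flow be $\delta$-admissible on
$[t_1-\tau,t_1]$, where $0<\tau\leq1$. Then for every $j\geq0$,
\[
\|a(t_1)\|_{C^j}+\|s(t_1)\|_{C^j}\leq C(\Sigma,\delta,\tau,j).
\]
\end{proposition}

\begin{bfproof}
Put $n_j=1+\|a\|_{W^{j,2}}$ and $E_l=1+\|\Delta^la\|_{L^2}^2$ for
$l\geq1$. Since $n_0\leq C$, the quantities $E_l$ and $n_{2l}^2$ are
comparable. By \eqref{eq:U}, the motion of the metric contributes at
most $CDE_l$ to $\frac d{dt}E_l$. So \eqref{eq:parabolic}, integration
by parts and Young's inequality give
\begin{equation}\label{eq:El}
\frac{d}{dt}E_l+\frac12E_{l+1}
\leq C\|\mathcal R\|_{W^{2l-2,2}}^2+C(1+D)E_l .
\end{equation}

\textit{Step 1: the critical estimate.}
Write $\mu^2=n_2$. By Theorem \ref{thm:elliptic} and interpolation,
\[
\|a\|_{L^\infty}\leq C\mu,\quad
\|s\|_{L^\infty}+\|v\|_{L^2}\leq C\mu^2,\quad
\|a\|_{L^4}\leq C\mu^{1/2},\quad
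\|\nabla a\|_{L^4}\leq C\mu^{3/2}.
\]
From \eqref{eq:s} and \eqref{eq:Moser} we get
$\|s\|_{W^{2,2}}\leq C\mu^3$, and then
$\|s*a\|_{W^{2,2}}\leq C\mu^4$. From \eqref{eq:U} and the embedding
$W^{1,4/3}\subset L^4$ we get
\[
\|\partial_th\|_{L^\infty}\leq C\mu^2,\qquad
\|\nabla U\|_{L^2}\leq C\mu^3,\qquad
\|U\|_{L^4}\leq C\|v\|_{L^2}\|a\|_{L^4}\leq C\mu^{5/2}.
\]
By H\"older's inequality, every term of $\mathcal R$ has $L^2$ norm at
most $C\mu^4$. Thus
\begin{equation}\label{eq:E1}
\frac{d}{dt}E_1+\frac12E_2\leq CE_1^2 .
\end{equation}
On the other hand, \eqref{eq:equiv} and the energy identity
\eqref{eq:energy} give
\[
\int_{t_1-\tau}^{t_1}E_1\,dt
\leq C\int_{t_1-\tau}^{t_1}(1+D^2)\,dt\leq C .
\]
Dividing \eqref{eq:E1} by $E_1$ and integrating, we find
$E_1(t)\leq CE_1(t')$ whenever $t_1-\tau\leq t'\leq t\leq t_1$.
Averaging in $t'$ yields $E_1\leq C/\tau$ on $[t_1-\tau/2,t_1]$. By
\eqref{eq:E1}, the integral of $E_2$ over this interval is bounded too.

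\smallskip
\textit{Step 2: higher derivatives.}
We work on $[t_1-\tau/2,t_1]$ and let constants depend on $\tau$. There
$n_2$, $D$, $\|a\|_{L^\infty}$ and $\|s\|_{L^\infty}$ are bounded. We
claim that
\begin{equation}\label{eq:tame}
\|\mathcal R\|_{W^{j,2}}\leq C_j\,n_{j+2}\qquad\text{for all }j\geq0 .
\end{equation}
By \eqref{eq:s} and \eqref{eq:Moser}, $\|s\|_{W^{j,2}}\leq Cn_j$.
Expressing $v$ through \eqref{eq:a} and using \eqref{eq:Moser} and
\eqref{eq:U}, we obtain
\[
\|s*a\|_{W^{j+2,2}}+\|vs\|_{W^{j,2}}+\|va\|_{W^{j,2}}
+\|U\|_{W^{j+1,2}}\leq Cn_{j+2},\qquad\|\partial_th\|_{C^j}\leq C .
\]
It remains to bound $\nabla^iU*\nabla^la$ in $L^2$ for $i+l\leq j+1$. If
$i=j+1$, we use the bound on $\|a\|_{L^\infty}$. If $i\leq j$, then by
interpolation
\[
\|\nabla^iU\|_{L^4}\|\nabla^la\|_{L^4}
\leq Cn_{i+2}\,n_{j+2-i}\leq Cn_2\,n_{j+2}.
\]
This proves \eqref{eq:tame}.

So \eqref{eq:El} becomes $\frac d{dt}E_l+\frac12E_{l+1}\leq C_lE_l$.
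Suppose that the integral of $E_l$ is bounded on an interval ending at
$t_1$. Arguing as in Step 1, we bound both $E_l$ and the integral of
$E_{l+1}$ on the second half of that interval. By induction every
$E_l(t_1)$ is bounded, and the proposition follows from Sobolev's
embedding.
\end{bfproof}

Given $\delta>0$ and a sequence of constants $C_j$, let $\mathscr K$
denote the set of conformal pairs with
\[
\inj h\geq\delta,\qquad
\|a\|_{C^j}+\|s\|_{C^j}\leq C_j\quad\text{for all }j .
\]
The next lemma recovers the immersion from its invariants.

\begin{lemma}\label{lem:length}
The set $\mathscr K$ is compact in $C^\infty$ modulo diffeomorphisms and
M\"obius transformations. If a flow lies in $\mathscr K$ on $[t_0,T)$,
where $T\leq\infty$, and $\int_{t_0}^TD\,dt<\infty$, then it converges in
$C^\infty$ to a conformal pair as $t\to T$.
\end{lemma}

\begin{bfproof}
For a pair in $\mathscr K$, choose $M\in O^+(4,1)$ that maps the frame
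$F$ at one point to a fixed frame. Integrating \eqref{eq:frame} along
geodesics, we bound $M\psi$, $MY$ and $M\hat\psi$ in every $C^j$. Also
$M\psi$ is bounded away from zero, since
$\langle\psi,\hat\psi\rangle=-1$. This proves compactness.

Let $\xi=\int_\Sigma\psi\,d\sigma_h$. It is a future timelike vector,
because $\Phi$ is not constant. By compactness, $M\xi$ stays in a compact
subset of the open future cone. Hence, in Euclidean norms,
\[
\|M\|=\|M^{-1}\|\leq C|\xi| .
\]
Along the flow, \eqref{eq:psi} and \eqref{eq:U} therefore give
\begin{equation}\label{eq:speed}
\|\partial_t\psi\|_{L^2}\leq C|\xi|D,\qquad
\|\psi\|_{C^j}\leq C_j'|\xi|,\qquad
\|\partial_th\|_{C^j}\leq C_j'D .
\end{equation}
By the last bound, $h(t)$ converges smoothly to a metric in
$\mathscr M$. The measure $d\sigma_h$ does not depend on $t$, so the
first bound gives $|\dot\xi|\leq CD|\xi|$. Thus $\xi$ stays bounded.
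Consequently $\psi(t)$ converges in $L^2$, is bounded in every $C^j$ and
stays away from zero. It converges smoothly by interpolation, and the
limit is the lift of a conformal immersion.
\end{bfproof}

\begin{bfproof}[Proof of Theorem \ref{thm:main}]
If $D(0)=0$, the flow is stationary, and all the claims follow from
Theorem \ref{thm:Bryant} and Proposition \ref{prop:Liouville}. Otherwise
the energy decreases at once. After a shift of time we may assume that
the energy bounds in the statement are strict.

\smallskip
\textit{The alternative.}
Suppose that $\inj h(t)$ does not tend to zero. Then there are
$\delta>0$ and $t_k\to T$ with $\inj h(t_k)\geq2\delta$ and
$\W\leq12\pi-\delta$. On the sphere $h$ is constant, and in positive
genus $2\inj h$ is the length of the shortest noncontractible loop. So,
by \eqref{eq:U}, there is $\eta>0$ such that $\inj h\geq\delta$ on every
interval $I\ni t_k$ with $\int_ID\,dt\leq2\eta$.

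Assume $T<\infty$. By \eqref{eq:energy} and the Cauchy--Schwarz
inequality, $\int_{t_k}^TD\,dt\leq\eta$ for large $k$.
Proposition \ref{prop:smoothing} and Lemma \ref{lem:length} then provide
a smooth limit at time $T$, and the flow extends by
Proposition \ref{prop:local}. This contradicts maximality, so $T=\infty$.

Let $\W_\infty$ be the limit of the energy, and let $\mathscr K$ be
defined by $\delta$ and the constants of
Proposition \ref{prop:smoothing} for $\tau=1$. Every pair in
$\mathscr K$ with energy $\W_\infty$ has a neighbourhood on which
\begin{equation}\label{eq:LS}
|\W-\W_\infty|^{1-\theta}\leq CD
\end{equation}
for some $\theta\in(0,\frac12]$ and $C$. This is obvious if $D\neq0$ at
that pair, and otherwise it is Theorem \ref{thm:LS} after a
stereographic projection. Both sides of \eqref{eq:LS} are invariant
under diffeomorphisms and M\"obius transformations. By compactness,
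\eqref{eq:LS} holds with uniform constants for all pairs in $\mathscr K$
whose energy is close enough to $\W_\infty$.

For large $k$ we have $\int_{t_k-1}^{t_k}D\,dt\leq\eta$. As long as
$\int_{t_k}^tD\,dt'\leq\eta$, the flow thus lies in $\mathscr K$ on
$[t_k,t]$. There \eqref{eq:energy} and \eqref{eq:LS} give
\[
\int_{t_k}^tD\,dt'\leq C\big(\W(\Phi(t_k))-\W_\infty\big)^\theta .
\]
The right-hand side is less than $\eta$ for large $k$. So this bound
holds for all $t\geq t_k$, and the flow converges by
Lemma \ref{lem:length}. The limit has $D=0$, so it is Willmore.

\smallskip
\textit{Spheres.}
Here $h$ is constant. By uniqueness, a sphere of revolution remains one.
In both cases of (i), the flow is therefore $\delta$-admissible on
$[0,T)$ for some $\delta$, and the argument above applies. By
\eqref{eq:gap} and \eqref{eq:energy}, there are constants $C,\nu>0$
depending only on $\delta$ with
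\begin{equation}\label{eq:exp}
\W(\Phi(t))-4\pi\leq C\e^{-2\nu t},\qquad
\int_t^\infty D\,dt'\leq C\e^{-\nu t}.
\end{equation}
So the limit is round.

\smallskip
\textit{Tori.}
Here $\partial_th$ is parallel and equals the average of $-2va$. With
$\W_0=\W(\Phi(0))$, \eqref{eq:L2} gives
$|\partial_th|\leq\sqrt{\W_0}\,D$. By \eqref{eq:energy},
\begin{equation}\label{eq:torus}
\e^{-\W_0\sqrt t}\,h(0)\leq h(t)\leq\e^{\W_0\sqrt t}\,h(0).
\end{equation}
This holds for any value of $\W_0$. Together with the alternative, it
proves (ii).

\smallskip
\textit{Energy below $8\pi$.}
Theorem \ref{thm:moduli} bounds $\inj h(t)$ from below, so the
alternative gives (iii).
\end{bfproof}

\begin{remark}\label{rmk:tori}
There are tori of revolution with energy arbitrarily close to $8\pi$
whose profile curve has turning number zero, and no Willmore torus of
revolution has such a profile; see \cite{DMSS}. The invariant flow
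preserves the symmetry and the turning number. For these data it exists
for all times and cannot converge, so the conformal class degenerates as
$t\to\infty$.
\end{remark}

\begin{bfproof}[Proof of Corollary \ref{cor:minmax}]
Take a family in $\mathcal F$ with energy at most $\beta+1/k<8\pi$, and
let it flow until time $2$. By Theorem \ref{thm:main} and
Proposition \ref{prop:local}, the result is again in $\mathcal F$. So one
of its members still has energy at least $\beta$. Along that flow line
there is a time in $[1,2]$ at which $D^2\leq1/k$. By
Theorem \ref{thm:moduli} and Proposition \ref{prop:smoothing}, the pairs
obtained in this way lie in a single set $\mathscr K$. By
Lemma \ref{lem:length}, a subsequence converges, modulo diffeomorphisms
and M\"obius transformations, to a Willmore immersion of energy $\beta$.
It is embedded by the Li--Yau inequality.
\end{bfproof}

\section{The Space of Immersed Spheres}

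\begin{bfproof}[Proof of Theorem \ref{thm:top}(i)]
Given $\Phi\in\mathscr I_c$, consider the orientation-preserving
conformal diffeomorphism from $(S^2,g)$ to the standard sphere that
fixes three given points. Let $h$ be the pull-back of the standard metric
by this map. It depends continuously on $\Phi$ \cite{ES}. The flow
starting from $(\Phi,h)$ defines a map
\[
[0,\infty]\times\mathscr I_c\to\mathscr I_c .
\]
This map fixes $\mathscr I_{4\pi}$ pointwise and takes values in
$\mathscr I_{4\pi}$ at $t=\infty$. It is continuous at finite times by
Proposition \ref{prop:local}.

Every datum has a neighbourhood on which the energy at time $1$ is at
most $12\pi-\delta$, for some $\delta>0$. On this neighbourhood,
Proposition \ref{prop:smoothing}, \eqref{eq:speed} and \eqref{eq:exp}
hold for $t\geq2$ with uniform constants. So the convergence as
$t\to\infty$ is locally uniform in the datum, in every $C^j$. Hence the
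map is continuous at $t=\infty$ as well.
\end{bfproof}

\begin{bfproof}[Proof of Theorem \ref{thm:top}(ii)]
\textit{Step 1: an invariant of loops.}
Fix a trivialization of $TS^3$. Let $\Phi_\vartheta$,
$\vartheta\in S^1$, be a loop of immersions. For $x\in S^2$, consider the
linear map on $\R^3=T_xS^2\oplus\R x$ that equals $d\Phi_\vartheta$ on
$T_xS^2$ and sends $x$ to $N$. This defines a map
\[
R:S^1\times S^2\to GL^+(3)\simeq SO(3).
\]
Its degree is invariant under homotopy and additive under concatenation
of loops. Since $\pi_1(\mathscr I_{4\pi})=\pi_1(SO(4))$ is finite, the
degree vanishes for loops in $\mathscr I_{4\pi}$. For loops of immersions
into $\R^3\subset S^3$ it can be computed with the standard
trivialization, as $\R^3$ is contractible.

\smallskip
\textit{Step 2: a loop with energy close to $12\pi$.}
For $q\in\CC$ consider the harmonic maps
\[
P_q(z)=\big(\tfrac13z^3-\bar q^2\bar z,\ \operatorname{Re}(qz^2)\big)
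\in\CC\times\R=\R^3 .
\]
With $z=x+iy$,
\begin{equation}\label{eq:Enneper}
\partial_xP_q=\big(z^2-\bar q^2,\ 2\operatorname{Re}(qz)\big),\qquad
\partial_yP_q=\big(i(z^2+\bar q^2),\ -2\operatorname{Im}(qz)\big).
\end{equation}
These vectors are orthogonal and have length $|z|^2+|q|^2$. So for
$q\neq0$ the map $P_q$ is a minimal immersion, namely Enneper's surface.

Flatten the unit sphere of $\R^3$ near both poles, by cutting off its
graph function at a small scale $r$. This changes the energy by
$O(r^2)$. Let $f:S^2\to\R^3$ be the triple cover of the resulting
surface, branched at the poles. For small $r$ we have $\W(f)<c$. Near
each branch point there is a coordinate $z$ in which $f=P_0$, up to a
rigid motion.

In each of these two charts replace $f$ by $P_0+\chi(P_q-P_0)$, where
$\chi$ is a fixed cut-off function equal to $1$ near $z=0$. The new map
has $H=0$ where $\chi=1$. On the rest of the chart it converges smoothly
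to the immersion $P_0$ as $q\to0$. Fix a small $q\neq0$ at the second
branch point, and let $q$ vary in a small disc $\{|q|\leq\varepsilon\}$ at
the first. We obtain maps $f_q$ with $\W(f_q)<c$, whose differential is
injective except at $(q,z)=(0,0)$. The circle $|q|=\varepsilon$ gives a
loop in $\mathscr I_c$.

\smallskip
\textit{Step 3: its degree.}
The map $R$ of this loop extends to
$(\{|q|\leq\varepsilon\}\times S^2)\setminus\{(0,0)\}$. Its degree
therefore equals, up to sign, the degree of the normalized frame
\eqref{eq:Enneper} on a small three-sphere $|z|^2+|q|^2=\text{const}$.
On that sphere the frame determines $z^2$, $q^2$ and $qz$, hence
determines $(q,z)$ up to sign. It thus induces a continuous injection
$S^3/\{\pm1\}\to SO(3)$, which must be a homeomorphism. So the degree is
$\pm2$, and the loop is not homotopic to a loop in $\mathscr I_{4\pi}$.

Finally, suppose that the flow converged to a round sphere for every
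member of this loop. By compactness and continuous dependence, the whole
loop would enter $\mathscr I_{12\pi}$ in finite time. Part (i) would then
deform it into $\mathscr I_{4\pi}$, a contradiction.
\end{bfproof}

\appendix

\section{Short-Time Existence}\label{app}

\begin{proposition}\label{prop:local}
Every conformal pair $(\Phi_0,h_0)$ is the initial datum of a unique
maximal invariant Willmore flow. On compact time intervals, the solution
exists for nearby data and depends continuously on them in $C^\infty$.
\end{proposition}

\begin{bfproof}
\textit{Step 1: removing the gauge condition.}
Consider curves of conformal pairs with
$\partial_t\Phi=-\e^{4\lambda}\delta\W+d\Phi(X)$, where $X$ is now
arbitrary. If $\Sigma=S^2$, require also
\begin{equation}\label{eq:gauge}
\int_\Sigma y\,\tr_h(\partial_th-\Lie_Xh)\,d\sigma_h=0
\qquad\text{for all }y\in\ker(\Delta_h+2).
\end{equation}
This class of curves is stable under time-dependent reparametrizations,
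and it contains the invariant flows.

The tangent space of $\mathscr M$ is the direct sum of the
divergence-free tracefree symmetric tensors and the Lie derivatives of
$h$. So we can write $\partial_th-\Lie_Xh=Q-\Lie_Uh$, with $Q$ in the
first summand and a unique $U$ orthogonal to the Killing fields. In
positive genus every conformal Killing field is Killing. On the sphere
the remaining ones are the fields $\nabla y$, and \eqref{eq:gauge} says
that $U$ is orthogonal to them. Hence reparametrization by the flow of
$U-X$ turns the curve into an invariant flow. No other reparametrization
starting at the identity does so. It is therefore enough to solve the
problem among the normal graphs $\Phi_u=\cos u\,\Phi_0+\sin u\,N_0$.

\smallskip
\textit{Step 2: a parabolic equation.}
The metrics in $\mathscr M$ conformal to the metric of $\Phi_u$ form a
family $h(u,p)$, $p\in\R^d$, with $h(0,0)=h_0$. Here $d=3$ on the sphere
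and $d=0$ otherwise. Let $c^k$ be the little H\"older space of order
$k+\frac12$. For $k\geq2$, the map $(u,p)\mapsto h$ is smooth from an
open set of $c^{k+1}\times\R^d$ to $c^k$. This follows from the implicit
function theorem, applied to Liouville's equation with the area
constraint in positive genus, and to the Beltrami equation with three
fixed points on the sphere.

The derivatives of $h$ in $p$ span the tensors $yh$, so
\eqref{eq:gauge} can be solved for $\dot p$. The problem becomes
\[
\partial_tu=-\tfrac12h^{ij}h^{lm}\partial^4_{ijlm}u+B(u,p),\qquad
\dot p=\ell(u,p)\,\partial_tu .
\]
For $k\geq3$, the map $B$ is smooth from an open set of
$c^{k+3}\times\R^d$ to $c^k$, and $\ell(u,p):c^k\to\R^d$ is bounded,
linear and smooth in $(u,p)$.

After substituting the first equation into the second, the right-hand
side is a smooth map from an open set of $c^{k+4}\times\R^d$ to
$c^k\times\R^d$. Up to lower order terms its derivative is triangular,
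with a strongly elliptic operator and $0$ on the diagonal. The theory of
\textsc{Angenent} \cite{Ang} gives local existence, uniqueness and
continuous dependence. The metric $h$ has the same spatial regularity as
$\nabla u$. So linear Schauder estimates show that the existence time
does not depend on $k$, and the solution is smooth.
\end{bfproof}

{\small
\noindent\textbf{Keywords}
Willmore energy, M\"obius-invariant gradient flow, conformal
parametrization, long-time convergence, spaces of immersions,
Enneper's surface.
}

\end{document}
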